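\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\exend}{\hfill $\Diamond$}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
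\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Torsion growth for arithmetic hyperbolic manifolds]
{Exponential growth of torsion in the middle homology of arithmetic
hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Closed arithmetic hyperbolic manifolds of simplest type and odd
  dimension $2m+1\geqslant 5$ are considered. We prove that each of
  them has a finite cover with an exhausting tower of regular covers
  along which the torsion of the $m$-th integral homology grows
  exponentially in the volume. This is the order of growth, and the
  degree, predicted by $L^2$-torsion. The proof combines a finite
  renormalisation scheme for the Reidemeister torsion, the Plancherel
  formula, and a uniform estimate for Mahler measures.
\end{abstract}

\maketitle

\section{Introduction}

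A closed hyperbolic manifold of dimension $2m+1$ has non-zero
$L^2$-torsion. Following Bergeron and Venkatesh \cite{BV} and L\"{u}ck
\cite{Lueck13}, one therefore expects the torsion in the $m$-th
homology of its finite covers to grow exponentially as their
injectivity radius tends to infinity. No faster growth is possible
\cite{BGS}. Exponential growth is known for the homology with
coefficients in a strongly acyclic local system \cite{BV}, where the
Laplacians have a uniform spectral gap.

For the ordinary homology, there is no such gap, and much less is
known. In dimension three, L\^{e} \cite{Le18} proved the conjectured
upper bound, and pointed out that no example with a positive rate was
available. Large torsion has been found in towers that need not be
regular \cite{Liu19} and in sequences that do not cover a fixed
manifold \cite{BD}, while some cofinal towers of cusped manifolds have
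no torsion at all \cite{Guo}. Exponential growth occurs for certain
right-angled Artin groups, for a reason specific to one prime
\cite{AOS}. The natural general approach, via the approximation of
Fuglede--Kadison determinants, has met with a counterexample
\cite{Kam}. To the best of our knowledge, it has remained open whether
any closed hyperbolic manifold of dimension at least five has an
exhausting tower of regular covers with exponential torsion growth.
Our result reads as follows.

\begin{theorem}\label{thm:main}
  Let\/ $M$ be a closed arithmetic hyperbolic manifold of simplest
  type and of dimension\/ $2m+1\geqslant 5$. Then, there are a prime\/
  $p$ and a tower of connected finite covers\/
  $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ with the following
  properties.
\begin{enumerate}\itemsep=2pt
\item Each\/ $M_i\to M_1$ is regular, and its degree is a power of\/ $p$.
\item One has\/ $\bigcap_i\pi_1(M_i)=\{1\}$, so the injectivity radius
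  of\/ $M_i$ tends to infinity.
\item The torsion in the middle degree satisfies
\[
   \liminf_{i\to\infty}\,
   \frac{\log\lvert\tors H_m(M_i;\ZZ)\rvert}{\vol(M_i)}
   \,\geqslant\,\frac{1}{\vol(M_1)}\,>\,0 .
\]
\end{enumerate}
\end{theorem}

We do not obtain the conjectured value of the limit, and we make no
claim about congruence towers.

One step has a parallel in diffraction theory. For a family of
inflation tilings, Baake, Grimm and Ma\~{n}ibo \cite{BGM} pass from
exact renormalisation relations to a Fourier matrix, and compare a
logarithmic Mahler measure with half the logarithm of the multiplier.
Their estimate, based on Jensen's inequality and Parseval's equation,
is uniform in the number of digits, so that the comparison is decided
once this number is large. We shall find a Fourier matrix with $q$
digits inside the Reidemeister torsion of a cover of $M$, for any $q$.
Here, the digits carry independent phases, and the uniform estimate
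runs in the opposite direction: the Mahler measure per sheet is at
least $\log\sqrt{q}$ minus a constant.

Two ideas are borrowed. The passage from Mahler measures to
torsion in abelian covers is due to Silver and Williams \cite{SW} and
L\^{e} \cite{Le14}. Isolating a family of closed orbits on a face of a
Newton polytope, in a suitable finite cover, is the method by which
Liu \cite{Liu20} and Hadari \cite{Hadari} found virtual homological
eigenvalues of pseudo-Anosov maps. In higher dimensions, however, no
fibration or flow is at our disposal, and the torsion is a quotient in
which everything might cancel. It is the Plancherel formula that rules
this out.

After collecting our tools in Section~\ref{sec:setting}, we express
the torsion by closed paths and derive the renormalisation relation in
Section~\ref{sec:disp}. Section~\ref{sec:many} shows that many closed
paths survive all cancellations, and Section~\ref{sec:free} isolates a
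free system of them. The proof is completed in
Section~\ref{sec:mahler}, with the uniform estimate deferred to an
Appendix.

\section{Setting and general results}\label{sec:setting}

\subsection{The manifolds}

Put $n=2m+1$. That $M$ is of \emph{simplest type} means that
$\pi_1(M)$ is commensurable with the group of integral automorphisms
of a quadratic form over a totally real number field, of signature
$(n,1)$ at one real place and definite at the others. The hyperplanes
of $\HH^n$ that are defined over this field are dense among all
hyperplanes, and their stabilisers act cocompactly on them.

\begin{fact}[\cite{BHW,HW}]\label{fact:special}
  The group\/ $\pi_1(M)$ has a subgroup\/
  $G\subset\mathrm{SO}_0(n,1)$ of finite index that embeds into a
  right-angled Artin group, and such that each convex cocompact
  subgroup of\/ $G$ is a retract of a subgroup of finite index. \qed
\end{fact}

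Consequently, $G$ is residually a finite $p$-group for every prime $p$
\cite{DK}, and its convex cocompact subgroups are separable. All this
is inherited by subgroups of finite index, so we may also assume that
$G$ is residually finite rationally solvable (RFRS) \cite{Agol}.
Recall that the centraliser of any $g\ne1$ in $G$ is infinite cyclic,
and that roots in $G$ are unique.

\subsection{Alexander polynomials and Mahler measures}

For $N\subset G$ of finite index, put $M_N=N\backslash\HH^n$ and
$\varLambda_N=H_1(N;\ZZ)/\tors$. The \emph{Alexander polynomial}
$\varDelta_{N,j}\in\ZZ[\varLambda_N]$ is the order of the
$\ZZ[\varLambda_N]$-module $H_j(M_N;\ZZ[\varLambda_N])$. If all these
modules are torsion, the Reidemeister torsion of $M_N$ over the field
$\QQ(\varLambda_N)$ is
\begin{equation}\label{eq:turaev}
   \tau_N\,=\,\prod_j \varDelta_{N,j}^{(-1)^{j+1}},
\end{equation}
up to a sign and a monomial \cite[Thm.~4.7]{Turaev}.

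The logarithmic Mahler measure $\fm(P)$ of a Laurent polynomial
$P\ne0$ is the mean of $\log\lvert P\rvert$ over the unit torus. It is
additive, it does not change when the lattice of exponents is embedded
into a larger one, and it is non-negative for integer coefficients.
For a homomorphism $c$ from the lattice to $\ZZ$, the \emph{initial
form} $\ini_c(P)$ is the sum of the terms of $P$ on which $c$ is
minimal. It is multiplicative, and Jensen's formula on the circles in
direction $c$ gives
\begin{equation}\label{eq:face}
    \fm(P)\,\geqslant\,\fm\bigl(\ini_c(P)\bigr).
\end{equation}

Let $N[k]$ be the kernel of $N\to\varLambda_N/k\varLambda_N$.

\begin{fact}\label{fact:abelian}
  If\/ $\varDelta_{N,j}\ne0$, one has\/
  $\;\displaystyle\lim_{k\to\infty}
  \frac{\log\lvert\tors H_j(M_{N[k]};\ZZ)\rvert}{[N:N[k]]}
  =\fm(\varDelta_{N,j})$. \qed
\end{fact}

L\^{e} \cite{Le14} proved this with an upper limit over all
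sublattices whose shortest vector tends to infinity. The form stated
here results from his work together with \cite[Thm.~1]{Dim}; compare
Remark~\ref{rem:end}.

\subsection{Twisted torsion}

For integers $l_0>l_1>\dots>l_m\geqslant1$, let $\rho_l$ be the
irreducible representation of $\mathrm{SO}_0(n,1)$ with highest weight
$(l_i-m+i)_{0\leqslant i\leqslant m}$. Define
\[
   V(l)\,=\prod_{i<j}(l_i^2-l_j^2)\quad\text{and}\quad
   \varTheta_m(l)\,=\sum_{i=0}^{m}\int_0^{l_i}
   V(l_0,\dots,l_{i-1},t,l_{i+1},\dots,l_m)\dd t .
\]

\begin{fact}\label{fact:BV}
  Each\/ $M_N$ is acyclic with coefficients in\/ $\rho_l$. There is a
  constant\/ $c_m\ne0$, independent of\/ $l$, such that its
  Reidemeister torsion satisfies
\[
   \frac{\log\lvert\tau(M_N;\rho_l)\rvert}{\vol(M_N)}
   \,\longrightarrow\,c_m\,\varTheta_m(l)
\]
  along any sequence of covers whose injectivity radius tends to
  infinity. \qed
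\end{fact}

Indeed, $l_m\ne0$ means that $\rho_l$ is not fixed by the Cartan
involution. So, \cite[Lemma~4.1 and Thm.~4.5]{BV} give the acyclicity
and the convergence of the normalised analytic torsion to the
$L^2$-torsion, while analytic and Reidemeister torsion agree by
\cite{Mueller}. The integrands in $\varTheta_m$ are the Plancherel
polynomials that compute the $L^2$-torsion; see \cite[Sec.~5]{BV} and
\cite{MP}.

\section{Displacement structure and closed paths}\label{sec:disp}

\subsection{A determinant formula}

An epimorphism $\phi\colon G\to\ZZ$ grades the group ring $\QQ G$, and
we call $\phi(g)$ the \emph{degree} of $g$. The \emph{Novikov ring}
consists of the series $\sum_{k\geqslant k_0}Z_k$ with $Z_k\in\QQ G$
homogeneous of degree $k$. The following reduction is in the spirit of
\cite{PR}.

\begin{lemma}\label{lem:pencil}
  Let\/ $A$ be a square matrix over\/ $\QQ G$ that is invertible over
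  the Novikov ring. After adding an identity block, and multiplying on
  both sides by invertible matrices over\/ $\QQ G$, it takes the
  form\/ $1-T$ with\/ $T$ homogeneous of degree\/ $1$.
\end{lemma}

\begin{proof}
  We may assume that $A$ has no terms of negative degree. Elementary
  operations turn
  $\left(\begin{smallmatrix}a+bc&0\\0&1\end{smallmatrix}\right)$ into
  $\left(\begin{smallmatrix}a&-b\\c&1\end{smallmatrix}\right)$, and
  repeating this leads to $A=A_0+A_1$ with $A_k$ of degree $k$. Write
  $A^{-1}=\sum_kZ_k=Z_-+Z_+$, where $Z_-$ collects the negative
  degrees. With $\varepsilon=A_1Z_{-1}$ and $\varepsilon'=Z_{-1}A_1$,
  a comparison of degrees gives
\[
   AZ_-=\varepsilon,\quad AZ_+=1-\varepsilon,\quad
   Z_-A=\varepsilon',\quad Z_+A=1-\varepsilon'.
\]
  Thus, $\varepsilon'Z_+=Z_-(1-\varepsilon)$ and
  $(1-\varepsilon')Z_-=Z_+\varepsilon$, and all four products vanish
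  for reasons of degree. For $E=Z_-+Z_0$, we get $AE=1+A_1Z_0$ and
  $(1-\varepsilon')E=Z_0$. Hence, $A-A_1(1-\varepsilon')$ is a left
  inverse of $E$ over $\QQ G$. By Kaplansky's theorem on direct
  finiteness in characteristic $0$, it is an inverse.
\end{proof}

Call a representation $\pi$ of $G$ over a graded ring of complex
Laurent polynomials \emph{graded} if $\tr\pi(g)$ is homogeneous of
degree $\phi(g)$ for all $g$. If a matrix $U$ differs from $1$ by
terms of positive degree, the same is then true of $\det\pi(U)$.

\begin{prop}\label{prop:det}
  After passing to a subgroup of finite index, there are an
  epimorphism\/ $\phi\colon G\to\ZZ$, square matrices\/ $T_\pm$ over\/
  $\QQ G$ that are homogeneous of degree\/ $1$, and elements\/
  $u_*\in\QQ^{\times}$ and\/ $g_*\in G$ as follows. For each graded\/
  $\pi$, the twisted chain complex of\/ $M_G$ is acyclic over the
  field of fractions, with torsion
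\[
   \tau(\pi)\,=\,\pm\,u_*^{\dim\pi}\det\pi(g_*)\,
   \frac{\det\pi(1-T_+)}{\det\pi(1-T_-)} .
\]
\end{prop}

\begin{proof}
  Kielak \cite[Thm.~5.2]{Kielak} proved that a finite, free,
  $L^2$-acyclic chain complex over the rational group ring of a
  finitely generated RFRS group is acyclic over the Novikov ring of a
  subgroup of finite index, for all characters in a non-empty open
  cone. As $n$ is odd, this applies to the cellular chain complex
  $(C_*,\partial)$ of $\HH^n$ by \cite{Dodziuk}, and provides $\phi$.

  Truncate a chain contraction over the Novikov ring at a high degree.
  This gives $h$ over $\QQ G$ such that the chain map
  $U=\partial h+h\partial$ differs from $1$ by terms of positive
  degree. Then, $hU^{-1}$ is a chain contraction, both over the
  Novikov ring and after applying $\pi$. Consequently,
  $A=\partial U+h\colon C_{\mathrm{odd}}\to C_{\mathrm{even}}$ is
  invertible over the Novikov ring, and the torsion is the quotient of
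  $\det\pi(A)$ and $\det\pi(U_{\mathrm{odd}})$, in the order fixed by
  the convention in Eq.~\eqref{eq:turaev}. Apply
  Lemma~\ref{lem:pencil} to both matrices. The invertible factors have
  determinants of the stated form, because $K_1(\QQ G)$ is generated
  by $\QQ^\times$ and $G$ for any torsion-free hyperbolic group
  \cite{BLR}.
\end{proof}

\subsection{Renormalisation}

Put $T=T_+\oplus T_-$ and write $T^k=\sum_gT^k(g)\,g$, with rational
matrices $T^k(g)$. For matrices with this block structure, $\str$
denotes the difference of the traces of the two blocks. A
\emph{directed path} is a sequence $(x_j)$ in $G$ with
$T(x_j^{-1}x_{j+1})\ne0$, indexed so that $\phi(x_j)=j$. We call $g$
\emph{directed} if such a path leads from $1$ to $g$, and
\emph{periodic} if $\phi(g)>0$ and $g$ preserves a bi-infinite one.

Since $\phi$ is Lipschitz, directed paths are quasigeodesics in a word
metric, with uniform constants. By the Morse lemma, there are then
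numbers $\beta$ and $\ell$ with the following two properties.
Bi-infinite directed paths at bounded distance from each other are
$\beta$-close at each index. Finite directed paths with the same index
set that are $\beta$-close at both ends are $\beta$-close at each
index that is at least $\ell$ away from the ends.

For $\phi(g)>0$, define
\[
   I_\pm(g)\,=\sum_{x\in\ker\phi}\tr T_\pm^{\phi(g)}(x^{-1}gx)
   \quad\text{and}\quad I(g)\,=\,I_+(g)-I_-(g).
\]
These are finite weighted counts of the $g$-invariant directed paths.
So, they are class functions, and vanish unless $g$ is periodic. Let
$k_N(g)$ be the index of $\langle g\rangle$ in its centraliser in $N$.
The sum of $\tr T_\pm^{\phi(g)}(g')$ over all conjugates $g'$ of $g$
is $I_\pm(g)\,\phi(g)/k_G(g)$. Expanding the logarithm thus gives
\begin{equation}\label{eq:zeta}
   -\log\det\pi(1-T_\pm)\,=\sum_{g}\frac{I_\pm(g)}{k_G(g)}\,\tr\pi(g),
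\end{equation}
as formal series, where $g$ runs through the conjugacy classes of
positive degree.

The representation $\pi_N$ induced from $N\to\varLambda_N$,
$g\mapsto[g]$, is graded and has torsion $\tau_N$. In particular, all
$\varDelta_{N,j}$ are non-zero. By the formula for induced characters,
\begin{equation}\label{eq:zeta-N}
   -\log\det\pi_N(1-T_\pm)\,=\sum_{g}\frac{I_\pm(g)}{k_N(g)}\,[g],
\end{equation}
where the sum is now over the conjugacy classes of $N$ of positive
degree.

Let $\cS$ be the semigroup of directed elements of degree at least
$\ell$, and $\cB$ the finite set of elements of $\ker\phi$ of length
at most $\beta$. For $g\in\cS$, define the \emph{digit matrix}
\[
   D(g)\,=\,D_+(g)\oplus D_-(g)\quad\text{with}\quad
   D_\pm(g)\,=\,\bigl(T_\pm^{\phi(g)}(b^{-1}gb')\bigr)_{b,b'\in\cB}\, .
\]
Its size $\kappa$ does not depend on $g$.

\begin{lemma}\label{lem:reno}
  For\/ $g,g'\in\cS$, one has\/ $D(gg')=D(g)D(g')$ and\/
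  $I_\pm(g)=\tr D_\pm(g)$.
\end{lemma}

\begin{proof}
  With $k=\phi(g)$ and $k'=\phi(g')$, we have the exact relation
\[
   T^{k+k'}(b^{-1}gg'b')\,=\sum_{x\in\ker\phi}
   T^{k}(b^{-1}gx)\,T^{k'}(x^{-1}g'b').
\]
  A non-zero term gives a directed path from $b$ via $gx$ to $gg'b'$.
  Comparison with one from $1$ via $g$ to $gg'$ shows that $x\in\cB$.
  Likewise, a $g$-invariant directed path is $\beta$-close to one
  through $1$, so only $x\in\cB$ contribute to $I_\pm(g)$.
\end{proof}

\section{Abundance of closed paths}\label{sec:many}

So far, nothing prevents $I$ from being zero. We now show that it has
a large support.

\begin{prop}\label{prop:infinite}
  Infinitely many conjugacy classes of maximal cyclic subgroups of\/
  $G$ contain an element\/ $g$ with\/ $I(g)\ne0$.
\end{prop}

\begin{proof}
  Assume that only $\langle g_1\rangle,\dots,\langle g_s\rangle$ do,
  with $\phi(g_i)>0$. Let $\cB_i\subset\ker\phi$ be the set of points
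  that lie on a directed path invariant under some power of $g_i$.
  This set is finite, as all these paths are $\beta$-close. The
  matrices
  $A_i^{\pm}=\bigl(T_\pm^{\phi(g_i)}(b^{-1}g_ib')\bigr)_{b,b'\in\cB_i}$
  satisfy $I_\pm(g_i^k)=\tr\,(A_i^\pm)^k$ for all $k\geqslant1$. By
  Eq.~\eqref{eq:zeta}, the torsion is then a finite product,
\[
   \tau(\pi)\,=\,\pm\,u_*^{\dim\pi}\det\pi(g_*)\prod_{i=1}^{s}
   \frac{\det\bigl(1-A_i^+\otimes\pi(g_i)\bigr)}
        {\det\bigl(1-A_i^-\otimes\pi(g_i)\bigr)} .
\]

  Take $\pi=z^{\phi}\otimes\rho_l\otimes\CC[G/N]$, and call the
  resulting rational function $t_N(z)$. The eigenvalues of
  $\rho_l(g_i)$ have moduli $\ee^{\nu\lambda_i}$, where $\lambda_i$ is
  the translation length of $g_i$ and $\nu$ runs through the first
  coordinates of the weights of $\rho_l$, with multiplicity. Hence,
  Jensen's formula gives
\begin{equation}\label{eq:weights}
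   \frac{\fm(t_N)}{[G:N]}\,=\,\sum_\nu f(\nu),
\end{equation}
  with a function $f\colon\ZZ\to\RR$ that depends neither on $N$ nor
  on $l$.

  For a root of unity $z$, the twisted complex is a summand of the
  $\rho_l$-twisted complex of a finite cover, hence acyclic. So, $t_N$
  has neither zeros nor poles there, and
  $\prod_{z^k=1}\lvert t_N(z)\rvert$ is the modulus of the
  $\rho_l$-twisted torsion of a $k$-fold, possibly disconnected, cover
  of $M_N$. There are arbitrarily large $k$ for which $\alpha^k$ stays
  away from $1$ for all zeros and poles $\alpha$ of $t_N$. Along
  these, $\frac1k\sum_{z^k=1}\log\lvert t_N(z)\rvert$ converges to
  $\fm(t_N)$. If we let the injectivity radius of $M_N$ tend to
  infinity, Fact~\ref{fact:BV} and Eq.~\eqref{eq:weights} yield
\begin{equation}\label{eq:compare}
    c_m\vol(M_G)\,\varTheta_m(l)\,=\,\sum_\nu f(\nu).
\end{equation}

  Weyl's character formula, with all variables but the first tending
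  to $1$, shows that $\sum_\nu x^\nu$ is a constant multiple of
\[
   (x+x^{-1}-2)^{-m}\,\det\bigl(x^{l_i}+x^{-l_i},\;l_i^{2m-2},\dots,
   l_i^2,\;1\bigr)_{0\leqslant i\leqslant m}\, ,
\]
  where the constant only depends on $m$. Extend $x^\nu\mapsto f(\nu)$
  to a linear functional on $\RR(x)$. Then, Eq.~\eqref{eq:compare}
  provides a function $F$ such that, for all admissible $l$,
\[
   \varTheta_m(l)\,=\,\det\bigl(F(l_i),\;l_i^{2m-2},\dots,l_i^2,\;1
   \bigr)_{0\leqslant i\leqslant m}\, .
\]
  Fix $l'=(l_1,\dots,l_m)$ and vary $l_0$. The right-hand side is
  $F(l_0)V(l')$ plus a polynomial of degree at most $2m-2$. The
  left-hand side is a polynomial in $l_0$. Its summand with $i=0$ is
  odd, so the coefficient of $l_0^{2m}$ is $\varTheta_{m-1}(l')$.
  Therefore, $F$ is eventually a polynomial, and
  $\varTheta_{m-1}(l')/V(l')$ is one of its coefficients, hence
  independent of $l'$. Being homogeneous of degree $1$, this quotient
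  must vanish identically. This is absurd, as the coefficient of
  $l_1^{2m-1}$ in $\varTheta_{m-1}(l')$ is $V(l_2,\dots,l_m)/(2m-1)$.
\end{proof}

Reduction modulo a prime turns this into an unlimited supply of
digits.

\begin{prop}\label{prop:digits}
  There are a prime\/ $p$, which divides no denominator of\/ $T$, and
  a matrix\/ $\theta=\theta_+\oplus\theta_-$ over\/ $\FF_p$ with\/
  $\str\theta\ne0$ as follows. For each\/ $q$, there are distinct\/
  $w_0,\dots,w_q\in\cS$ of equal degree with\/
  $D(w_i)\equiv\theta\bmod p$.
\end{prop}

\begin{proof}
  An element with $I(g)\ne0$ is conjugate to a directed one, and only
  finitely many directed elements lie outside $\cS$. By
  Proposition~\ref{prop:infinite}, we can thus choose $\kappa+1$
  elements of $\cS$ with $I\ne0$, no two of which have conjugate
  non-trivial powers. Choose $p$, prime to all denominators, such that
  these values of $I$ are non-zero modulo $p$.

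  Let $\cA$ be the algebra over $\overline{\FF}_p$ spanned by the
  reductions of the $D(g)$ with $g\in\cS$. Modulo its radical, it is a
  product of at most $\kappa$ matrix algebras, and $\str$ is a linear
  combination of their traces. Hence, there is a factor with a
  non-zero coefficient in which two of our elements, $u$ and $v$ say,
  have non-zero trace. Replacing them by powers, we may assume that
  $\phi(u)=\phi(v)$ and that their images in $\cA$ are idempotent.
  They remain non-zero in that factor.

  Since the factor is simple, there is an $x\in\cS$ such that $uxv$ is
  non-zero in it. Since its trace form is non-degenerate, there is a
  $y\in\cS$ with $\str D(uxvy)\not\equiv0$. Let $\theta$ be the
  reduction of $D(uxvy)$, and put $w_i=u^{i+1}x\,v^{q+1-i}y$. These
  elements are distinct, because no non-trivial power of $u$ is
  conjugate to a power of $v$.
\end{proof}

\section{Isolating a free subsystem}\label{sec:free}

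With the constant $\gamma_\kappa$ from Lemma~A in the Appendix, fix
$q$ so large that
\begin{equation}\label{eq:q}
    \log\sqrt{q/\ee}\,\geqslant\,\gamma_\kappa+1 .
\end{equation}
For a power $J$ of $p$, consider the elements
\[
    a_i\,=\,w_0^{J}\,w_i^{(p^2-2)J}\,w_0^{J}\qquad(1\leqslant i\leqslant q).
\]
They have a common degree $L$, and $D(a_i)\equiv\eta:=\theta^{p^2J}$.
Since $\tr A^p=\tr A$ for matrices over $\FF_p$, we have
\begin{equation}\label{eq:frob}
    \str\eta^{p^k}\ne\,0\quad\text{for all }k\geqslant0 .
\end{equation}

\begin{prop}\label{prop:isolate}
  For large\/ $J$, the\/ $a_i$ freely generate a group\/ $K$, which
  lies in a subgroup\/ $G_1\subset G$ of finite index with the
  following properties.
\begin{enumerate}\itemsep=2pt
\item There is a retraction\/ $r\colon G_1\to K$.
\item The manifold\/ $M_{G_1}$ contains a closed, embedded,
  co-oriented, totally geodesic hypersurface\/ $Y$ whose dual class\/
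  $\psi$ satisfies\/ $\psi(a_i)=1$ for all\/ $i$.
\item The class\/ $c=\phi-L\psi$ satisfies\/ $c(g)\geqslant0$ for each
  periodic\/ $g\in G_1$, with equality only if\/ $g$ is conjugate in\/
  $G_1$ to a positive word in the\/ $a_i$.
\end{enumerate}
\end{prop}

\begin{proof}
  \emph{Normal forms.} Choose a hyperplane $W$ with cocompact
  stabiliser that crosses the axis of $w_0$ transversally, in a point
  $o$, and co-orient it by the direction of this axis. Let $C$ be a
  subgroup of finite index in its stabiliser in $G$ that preserves
  both sides.

  Write a reduced word in the $a_i^{\pm1}$ and the elements of
  $C\setminus\{1\}$ in terms of the $w_i$, and combine adjacent powers
  of $w_0$. We obtain a product of \emph{syllables}, which are
  elements of $C\setminus\{1\}$ or powers $w_i^k$ with
  $\lvert k\rvert\geqslant J$. Adjacent powers have different indices,
  and the neighbours of an element of $C$ are powers of $w_0$. Apply
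  the partial products to $o$ to get a broken geodesic. The $w_i$ are
  distinct and of equal degree, so no two of them commute or share a
  fixed point at infinity. Hence, the angles of the broken geodesic
  are bounded below, uniformly in $C$ and in large $J$.

  Take $J$ large, and $C$ so small that its non-trivial elements move
  $o$ far. Then, all these broken geodesics are quasigeodesics, with
  constants independent of $J$ and $C$. This remains true if an
  initial power of $w_0$ is preceded by any segment in $W$, and
  similarly at the other end. Three consequences follow. First, $K$ is
  free, $K^+=\langle K,C\rangle$ is the free product $K*C$, and both
  groups are convex cocompact. Second, $gW$ has distance greater than
  $1$ from $W$ for $g\in K^+\setminus C$. Third, the endpoint of an
  infinite reduced word lies strictly on that side of $W$ which is
  given by the sign of its first letter $a_i^{\pm1}$.

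  \emph{The cover.} By Fact~\ref{fact:special}, $K$ is a retract of a
  subgroup $G_2$ of finite index, and we choose $C\subset G_2$. Given
  $\varrho>0$, the separability of $K^+$ provides a subgroup
  $K^+\subset G_1\subset G_2$ of finite index such that each element
  of $G_1$ that moves $o$ by at most $\varrho$ lies in $K^+$. This
  gives (1). We shall take $\varrho$ large. All constants
  $b,b_1,b_2$ below may depend on $J$ and $C$, but not on $\varrho$.

  As $C$ is cocompact on $W$, any $g\in G_1$ for which $gW$ comes
  within a given distance of $W$ lies in $K^+$, once $\varrho$ is
  large. So, $C$ is the stabiliser of $W$ in $G_1$, and distinct
  $G_1$-translates of $W$, which we call \emph{walls}, have distance
  greater than $1$. Thus, $Y=C\backslash W$ is embedded, and
  $\psi(C)=0$. For the same reason, a wall that crosses the axis of
  $a_i$ is of the form $g^{-1}W$ with $g\in K^+$. Unless
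  $g\in C\langle a_i\rangle$, the reduced forms of $ga_i^{\infty}$ and
  $ga_i^{-\infty}$ have the same first letter from $K$. The axis
  therefore crosses precisely the walls $a_i^kW$ with $k\in\ZZ$, all
  positively, which proves (2). In particular, for $h\in K^+$, the
  number $c(h)$ is the sum of the degrees of the syllables of $h$ that
  lie in $C$.

  \emph{Positivity.} Map directed paths to broken geodesics in $\HH^n$
  by $x\mapsto xo$. Along them, the degree grows at a definite rate.
  If a directed path follows a syllable in the same direction, within
  the uniform distance given by the Morse lemma, then this syllable
  has positive degree, provided that $J$ and $C$ were chosen to make
  all syllables long enough. We use this in two ways.

  (a) Let $g\in K^+$ be periodic, and cyclically reduced without loss
  of generality. If $g\in C$, then $c(g)=\phi(g)>0$. Otherwise, its
  directed path follows the broken geodesic of $\cdots ggg\cdots$, so
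  all syllables have positive degree. Hence, no $a_i^{-1}$ occurs, and
  $c(g)\geqslant0$, with equality only if $g$ is a positive word.

  (b) Let $h\in K^+$, and let a directed path start within distance
  $b$ of $o$ and end within distance $b$ of $ho$. All syllables of
  $h$, apart from a bounded number at the two ends, have positive
  degree, and the degrees of the exceptions are bounded below. Hence,
  $c(h)\geqslant-b_1$, where $b_1$ depends on $b$.

  Now, let $g\in G_1$ be periodic, with invariant directed path
  $(x_j)$. If this path meets no wall, then $c(g)=\phi(g)>0$.
  Otherwise, mark each $j$ for which the step from $x_jo$ to
  $x_{j+1}o$ meets a wall. For a suitable $b$, we can choose
  $h_j\in G_1$ with $h_jo$ within distance $b$ of $x_jo$, for all
  marked $j$ and equivariantly under $g$. For consecutive marked
  indices $j<j'$, one can join $h_jo$ to $h_{j'}o$ with a bounded
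  number of wall crossings, so
\[
    c(h_j^{-1}h_{j'})\,\geqslant\,j'-j-b_2 .
\]
  Call this gap \emph{long} if $j'-j>b_1+b_2$. For any other gap, we
  have $h_j^{-1}h_{j'}\in K^+$, once $\varrho$ is large. If there is
  no long gap, then $h_j^{-1}gh_j\in K^+$, and (a) applies. Otherwise,
  a period consists of long gaps and of equally many maximal runs
  between them. Each long gap contributes more than $b_1$ to $c(g)$,
  and each run at least $-b_1$, by (b). So, $c(g)>0$.
\end{proof}

\section{Analysis via Mahler measures}\label{sec:mahler}

In this section, $N$ is a subgroup of $G_1$ of $p$-power index that is
\emph{fully invariant}, meaning mapped into itself by each
endomorphism of $G_1$. Then, $N$ is normal and $r$ retracts it onto
$K'=K\cap N$. Put $d=[G_1:N]$ and $s=[K:K']$.

\subsection{The Fourier matrix}

Let $\varGamma$ be the directed Cayley graph of the $p$-group $K/K'$
with respect to $a_1,\dots,a_q$. It is strongly connected, with $s$
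vertices and fundamental group $K'$. Give each edge $e$ a variable
$z_e$, let $a_e$ be its label, and let $E_e$ be the matrix unit
indexed by its two endpoints. Define
\[
   B_\pm(z)\,=\sum_e z_e\,E_e\otimes D_\pm(a_e)\quad\text{and}\quad
   P_\pm(z)\,=\,\det\bigl(1-B_\pm(z)\bigr).
\]
The polynomials $P_\pm$ have constant term $1$, and their exponents
lie in the lattice $H_1(K';\ZZ)$ of cycles of $\varGamma$. The
exponents of their factors then lie in this lattice as well, as one
sees from the Newton polytopes. On it, $\psi$ is the total degree.

Choose representatives $x\in\ker r$ for the $d/s$ cosets in $G_1/NK$.
Conjugation by $x$ induces a map
$\iota_x\colon H_1(K';\ZZ)\to\varLambda_N$ that preserves $\psi$, and
$r$ induces a common left inverse of all $\iota_x$.

\begin{lemma}\label{lem:initial}
  Up to a rational multiple of a monomial, one has\/
  $\,\ini_c(\tau_N)=\prod_x\iota_x(P_+/P_-)$.
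\end{lemma}

\begin{proof}
  By Proposition~\ref{prop:isolate}(3), the series in
  Eq.~\eqref{eq:zeta-N} is supported in $\{c\geqslant0\}$. So, the
  initial form of $\det\pi_N(1-T_\pm)$ is obtained by keeping the
  terms with $c=0$, which belong to the $G_1$-conjugates of positive
  words.

  If $y^k\in K$ with $k\ne0$, then $y=r(y)$ by the uniqueness of
  roots. Hence, $K$ contains the centraliser in $G_1$ of each of its
  non-trivial elements. If $y\in G_1$ conjugates such an element into
  $K$, then $r(y)^{-1}y$ centralises it, so $y\in K$. The relevant
  conjugacy classes of $N$ are therefore represented, exactly once
  each, by the $xgx^{-1}$, where $g$ runs through the classes of $K'$
  given by closed directed walks in $\varGamma$. Moreover,
  $k_N(xgx^{-1})=k_{K'}(g)$. By Lemma~\ref{lem:reno}, the sum of
  $I_\pm(g)[g]/k_{K'}(g)$ over these $g$ equals
  $\sum_k\frac1k\tr B_\pm^k=-\log P_\pm$. Now, apply
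  Proposition~\ref{prop:det}.
\end{proof}

\begin{lemma}\label{lem:factor}
  There is a primitive irreducible integer polynomial\/ $R$, with
  different multiplicities in\/ $P_+$ and\/ $P_-$, such that\/
  $\deg R\geqslant s$ and\/ $\fm(R)\geqslant s$.
\end{lemma}

\begin{proof}
  Consider $Q(z)=\det\bigl(1-\sum_ez_eE_e\bigr)$. Its monomials
  correspond to the families of vertex-disjoint simple directed
  cycles, and have coefficients $\pm1$. Those of degree $s$ are the
  perfect matchings of a $q$-regular bipartite multigraph on $2s$
  vertices, of which there are at least $(q/\ee)^s$ by
  \cite{Schrijver}. All exponents are vectors with entries $0$ and
  $1$, hence vertices of the Newton polytope.

  Also, $Q$ is irreducible over any field. Indeed, it has degree $1$
  in the variables of the edges that leave a given vertex, so these
  occur in only one factor of a factorisation. The variables of a
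  simple cycle occur in a common factor too, because $Q$ restricts to
  the irreducible polynomial $1-\prod z_e$ on them. Since $\varGamma$
  is strongly connected, one factor contains all variables.

  Modulo $p$, all digit matrices $D(a_e)$ equal $\eta$, so
  $P_\pm(z)\equiv\prod_\alpha Q(\alpha z)$, where $\alpha$ runs
  through the eigenvalues of the block $\eta_\pm$. These two
  reductions are different. To see this, restrict them to a cycle
  labelled by $a_1$, whose length is some $p^k$. They become
  $\det\bigl(1-\eta_\pm^{p^k}\prod z_e\bigr)$, and
  Eq.~\eqref{eq:frob} applies.

  By Gauss's lemma, each $P_\pm$ is a $p$-adic unit times a product of
  primitive irreducible integer polynomials. One of them, $R$, must
  have different multiplicities in $P_+$ and $P_-$ and a non-constant
  reduction. This reduction is divisible by some $Q(\alpha z)$ with
  $\alpha\ne0$. So, $\deg R\geqslant s$. Since a Minkowski sum has at
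  least as many vertices as each summand, $R$ has at least $(q/\ee)^s$
  non-zero coefficients, all of them integers. Finally, $R$ has degree
  at most $\kappa$ in the variables of the edges that leave any one
  vertex. Lemma~A and Eq.~\eqref{eq:q} now give
\[
   \fm(R)\,\geqslant\,s\log\sqrt{q/\ee}\,-\,\gamma_\kappa s
   \,\geqslant\,s .\qedhere
\]
\end{proof}

\subsection{Locating the degree}

The \emph{width} of a Laurent polynomial is the difference between the
largest and the smallest value of $\psi$ on its exponents. It is
additive, and does not increase under $\ini_c$. Let $Y_N$ be the
preimage of $Y$ in $M_N$. The following bound is of the same kind as
McMullen's inequality for the Alexander norm \cite{McM}.

\begin{lemma}\label{lem:width}
  The width of\/ $\varDelta_{N,j}$ is at most the Betti number\/
  $b_j(Y_N)$.
\end{lemma}

\begin{proof}
  Let $\psi(N)=k\ZZ$ with $k>0$, let $\varLambda\subset\varLambda_N$
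  be the kernel of $\psi$, and let $X\to M_N$ be the cover with group
  $\varLambda_N$. The vector space
  $H_j(X)\otimes_{\ZZ[\varLambda]}\QQ(\varLambda)$ has finite
  dimension, equal to the width divided by $k$. The preimage of $Y$ in
  $X$ is the union of separating level sets $X_i$ with $i\in\ZZ$, and
  the quotients $X_1/\varLambda,\dots,X_k/\varLambda$ partition $Y_N$.
  Cycles that represent a basis can be translated to either side of
  $X_i$, where they still represent a basis. By the Mayer--Vietoris
  sequence, the whole space thus comes from
  $H_j(X_i)\otimes_{\ZZ[\varLambda]}\QQ(\varLambda)$. The latter has
  dimension at most $b_j(X_i/\varLambda)$, since the ranks of the
  boundary maps cannot increase under specialisation to the trivial
  character. Now, sum over $1\leqslant i\leqslant k$.
\end{proof}

\begin{prop}\label{prop:lower}
  One has\/
  $\;\fm(\varDelta_{N,m})\geqslant[G_1:N]-\sum_{j\ne m}b_j(Y_N)$.
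\end{prop}

\begin{proof}
  Each $\iota_x$ is split injective, so it maps irreducible Laurent
  polynomials to irreducible ones. If $\iota_x(R)$ is associate to
  $\iota_{x'}(R')$ for an irreducible factor $R'$ of $P_+P_-$, the
  common left inverse shows that $R'$ is associate to $R$. Hence, no
  $\iota_x(R)$ is cancelled in Lemma~\ref{lem:initial}, and
  $\prod_x\iota_x(R)$ divides $\prod_j\ini_c(\varDelta_{N,j})$ by
  Eq.~\eqref{eq:turaev}. As $R$ is primitive, this holds in
  $\ZZ[\varLambda_N]$.

  Distribute these $d/s$ irreducible factors among the degrees $j$.
  Each has width at least $s$, because $R(0)\ne0$. By
  Lemma~\ref{lem:width}, at most $b_j(Y_N)/s$ of them go to degree
  $j$. So, at least $\bigl(d-\sum_{j\ne m}b_j(Y_N)\bigr)/s$ of them go
  to degree $m$. The claim follows from Lemma~\ref{lem:factor} and
  Eq.~\eqref{eq:face}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
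  Put $N_1=G_1$. Given $N_i$, let $N_i'=[N_i,N_i]N_i^p$ and
  $N_{i+1}=N_i'[k_i]$, where $k_i$ is a power of $p$. By
  Fact~\ref{fact:abelian}, we can choose $k_i$ so large that
\[
   \frac{\log\lvert\tors H_m(M_{N_{i+1}};\ZZ)\rvert}{[G_1:N_{i+1}]}
   \,\geqslant\,\frac{\fm(\varDelta_{N_i',m})}{[G_1:N_i']}-\frac1i .
\]
  All these subgroups are fully invariant in $G_1$ and of $p$-power
  index. Their intersection is trivial, since $G_1$ is residually a
  finite $p$-group. The closed hyperbolic manifold $Y$ has dimension
  $2m$, so its $L^2$-Betti numbers vanish outside degree $m$
  \cite{Dodziuk}. By L\"{u}ck's approximation theorem \cite{Lueck94},
  $b_j(Y_{N_i'})/[G_1:N_i']$ thus tends to $0$ for $j\ne m$.
  Proposition~\ref{prop:lower} now shows that the lower limit of the
  right-hand side is at least $1$. The manifolds $M_i=M_{N_i}$ have
  all the required properties.
\end{proof}

\begin{remark}\label{rem:end}
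  The preprint \cite{Dim} is only needed to arrange the covers into a
  regular tower. If one applies L\^{e}'s original theorem to the terms
  of the derived $p$-series of $G_1$, one still obtains finite covers
  of $M$ whose injectivity radius tends to infinity and which satisfy
  the inequality in Theorem~\ref{thm:main}(3). \exend
\end{remark}

\section*{Appendix}

By Jensen's inequality and Parseval's equation, one has
$\fm(R)\leqslant\log\|R\|_2$, where $\|R\|_2$ is the Euclidean norm of
the coefficient vector; this is the estimate used in
\cite[Appendix]{BGM}. We need a converse in which the loss does not
depend on the number of variables.

\begin{lemmaA}
  For each\/ $\kappa$, there is a constant\/ $\gamma_\kappa$ as
  follows. If the variables of a polynomial\/ $R\ne0$ are divided
  into\/ $s$ groups, of any sizes, and\/ $R$ has total degree at
  most\/ $\kappa$ in each group, then\/
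  $\fm(R)\geqslant\log\|R\|_2-\gamma_\kappa s$.
\end{lemmaA}

\begin{proof}
  Let $f\ne0$ be a non-negative real polynomial of degree at most
  $2\kappa$ on a convex body of any dimension, equipped with its
  uniform probability measure. By Carbery and Wright \cite{CW}, the
  set $\{f\leqslant t\,\EE f\}$ has measure at most
  $C_0\kappa\,t^{1/(2\kappa)}$ for all $t>0$, with an absolute
  constant $C_0$. Integration gives
  $\EE\log f\geqslant\log\EE f-\gamma'_\kappa$, where $\gamma'_\kappa$
  only depends on $\kappa$.

  Let the variables of $R$ be independent and uniform in the unit
  disc, and let $f_j$ be the conditional expectation of
  $\lvert R\rvert^2$, given the first $j$ groups. As a function of the
  $j$-th group, $f_j$ is a polynomial of the above kind, with mean
  $f_{j-1}$. So, $\EE\log f_j\geqslant\EE\log f_{j-1}-\gamma'_\kappa$,
  and hence
\[
   \EE\log\lvert R\rvert^2\,\geqslant\,
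   \log\EE\lvert R\rvert^2-\gamma'_\kappa s .
\]
  The left-hand side is at most $2\,\fm(R)$, because
  $\log\lvert R\rvert$ is subharmonic in each variable. The monomials
  are orthogonal, and those of $R$ satisfy
  $\EE\lvert z^\alpha\rvert^2=\prod_e(\alpha_e+1)^{-1}\geqslant
  2^{-\kappa s}$. Thus,
  $\EE\lvert R\rvert^2\geqslant2^{-\kappa s}\|R\|_2^2$, and the claim
  holds with $2\gamma_\kappa=\gamma'_\kappa+\kappa\log2$.
\end{proof}

\end{document}
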